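\documentclass[12pt,a4paper,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{question}[lemma]{Question}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ii}{\mathrm i}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\fq}{\mathfrak q}
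\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sing}{Sing}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[Theta divisors singular in small codimension]
{An inverse theorem for theta divisors that are singular in small codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a principally polarized abelian variety of dimension $g$ without
exceptional Hodge classes, whose theta divisor is singular along a subvariety $S$
of codimension $c$. For $g$ large compared to $c$, we prove that $S$ can be
translated inside the theta divisor along a subvariety of dimension between $1$
and $c-1$, whose class is a multiple of the minimal class bounded in terms of $c$
alone. This follows from a uniform bound for theta duals, which we obtain from
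Bridgeland stability conditions.
\end{abstract}
\maketitle

\section*{Introduction}

Let $(A,\Theta)$ be a complex principally polarized abelian variety (p.p.a.v.) of
dimension $g$, and let $\theta$ be the class of $\Theta$. A general theta divisor
is smooth. Our aim is to show that when the singular locus of $\Theta$ has small
codimension, it is always accounted for by a subvariety of $A$ of small dimension
and small degree.

The classical examples come from curves. Write $c$ for the codimension of
$\Sing\Theta$ in $A$. Hyperelliptic Jacobians have $c=3$; here Schnell and Yang
\cite{SY} constructed an explicit log resolution of $(A,\Theta)$, and Budur and
Doan \cite{BD} found local equations. Other Jacobians have $c=4$, and general Prym
varieties have $c=6$. In each case the curve leaves a trace on the singular locus.
For a subvariety $S\subseteq A$, its \emph{theta dual} \cite{PP}
\[
 V(S)=\{a\in A \mid S+a\subseteq\Theta\}
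\]
is the largest closed subscheme $V$ for which the addition map $S\times V\to A$
factors through $\Theta$. In the three examples, and for large $g$, the theta dual
of $\Sing\Theta$ is a surface: $W_2(C)$, the difference surface $C-C$, and the sum
of the Abel--Prym curve with itself \cite{PP,W1,W2}. The classes of these surfaces
are $1$, $2$ and $4$ times the minimal class $\theta^{g-2}/(g-2)!$, whatever the
value of $g$.

The converse direction goes back to the work of Andreotti and Mayer \cite{AM} on
the Schottky problem. Ein and Lazarsfeld \cite{EL} proved that $c=2$ happens only
for products. Very recently, Meng--Popa \cite{MP} and Huang--Jiang \cite{HJ}
proved that $c=3$ happens only for hyperelliptic Jacobians. For $c\geq4$ there is
Beauville's classification in dimension at most five \cite{Be}, and there are
bounds for the number of moduli \cite{CG}, but we know of no earlier structure
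theorem in high dimension. The main result of this paper gives one for every $c$.

We say that $(A,\Theta)$ is \emph{Hodge general in codimension $\leq n$} if, for
all $l\leq n$, the only Hodge classes in $H^{2l}(A,\Q)$ are the multiples of
$\theta^l$. This holds for all $n$ if the Hodge group of $A$ is
$\mathrm{Sp}_{2g}$, as it is for very general members of the three families above.
By \cite[\S\S4--5]{Pi}, it holds whenever $\operatorname{End}(A)=\Z$, provided
that $2g$ is not of the form $a^n$ or $\binom{2n}{n}$ with $n\geq3$ odd.

\begin{mainthm}\label{thm:A}
For every $c\geq2$ there is an explicit constant $N(c)$ with the following
property. Let $(A,\Theta)$ be a p.p.a.v.\ of dimension $g\geq N(c)$ that is Hodge
general in codimension $\leq c+1$, and let $S\subseteq\Sing\Theta$ be an
irreducible subvariety of codimension $c$ in $A$. Then there is an irreducible
subvariety $V\subseteq A$, of some dimension $k$ with $1\leq k\leq c-1$, such that
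\[
 S+V\subseteq\Theta\qquad\text{and}\qquad
 [V]=m\cdot\frac{\theta^{g-k}}{(g-k)!}\quad\text{with }m\leq N(c).
\]
\end{mainthm}

The point is that $m$ does not depend on $g$; a complete intersection of
translates of $\Theta$ has $m=(g-k)!$. We deduce Theorem~\ref{thm:A} from a
statement about arbitrary subvarieties.

\begin{mainthm}\label{thm:B}
Let $(A,\Theta)$ be a p.p.a.v.\ of any dimension $g$ that is Hodge general in
codimension $\leq c+1$, and let $S\subseteq A$ be an irreducible subvariety of
codimension $c\geq 2$. If $V(S)$ is nonempty of dimension $k$, then $k\leq c-1$,
and the $k$-dimensional components of the scheme $V(S)$, counted with
multiplicities, have total class $m\,\theta^{g-k}/(g-k)!$ with $m\leq N(c)$.
\end{mainthm}

The bound on $k$ is known \cite[Lemma 4.4]{PP}; the bound on $m$ is new. For $k=0$
it says that \emph{if $S$ lies on more than $N(c)$ translates of $\Theta$, then it
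lies on infinitely many}.

Jacobians and Prym varieties have unusually short periods and small Seshadri
constants \cite{BS,La,Ba}. Theorem~\ref{thm:A} shows that a large singular locus
is enough to force this. For comparison, the Seshadri constant of a very general
p.p.a.v.\ grows linearly in $g$ \cite{La}.

\begin{maincor}\label{cor:C}
In the situation of Theorem~\ref{thm:A}, the Seshadri constant of $\Theta$ and the
minimal squared length of a nonzero period are both at most
$C\,g^{1-1/(2c-2)}$, where $C$ depends only on $c$.
\end{maincor}

\subsection*{Ideas of the proof}

To a complex $E$ and a real-rooted polynomial $P(\theta)$ we attach numbers
$h^i(E;P)\geq0$ with alternating sum $\int P(\theta)\ch(E)$. As a guide only, one
may think of $h^i(E;\theta^{g-l})$ as the normalized cohomology of $E$ on an
$l$-dimensional complete intersection of divisors of infinitesimal degree. The
numbers are defined by t-structures, so they come from Chern characters of actual
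objects, and in the Hodge general case $h^i(E;\theta^{g-l})$ is an \emph{integer}
multiple of $g!/l!$.

For $E=\cI_S(\Theta)$ and $l\geq c$, the integer belonging to $h^0$ is less than
$1$, hence zero. We then truncate $\cI_S(\Theta)$ in a suitable t-structure. At
the level $l=c+1$, where all constants are independent of $g$, integrality bounds
the invariants of the truncation. A depth argument carries this information up to
the level $l=g$, where it computes the class of $V(S)$.

The essential input is Chunyi Li's theorem that stability conditions exist on
every projective manifold \cite{Li1}; see also \cite{L7}. The relation between
interlacing roots and tilting is an idea from \cite{Li2}. The deformation in
\S\ref{sec:moves} is modelled on \cite{BMS,Liu}, and
Proposition~\ref{prop:unique} is a variant of a theorem in \cite{LMPSZ} about
products of curves. Our rank functions are close in spirit to those of
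Jiang--Pareschi \cite{JP} and Lahoz--Rojas \cite{LR}. The shape of
Theorem~\ref{thm:A} was suggested by the theorem of Ananyan and Hochster \cite{AH}
on polynomials that are singular in small codimension.

\subsection*{Outline of the paper}

In \S\ref{sec:stab} we produce a large family of stability conditions on $A$. The
rank functions are defined in \S\ref{sec:rank}, and the integrality and truncation
statements are proved in \S\ref{sec:int}. We apply all this to $\cI_S(\Theta)$ in
\S\ref{sec:ideal} and \S\ref{sec:proof}. Some problems are collected in
\S\ref{sec:questions}.

\subsection*{Notation}
\begin{itemize}
\item We put $L=\cO_A(\Theta)$, identify $\Pic^0(A)$ with $A$, and write $\alpha$
for its elements. The Fourier--Mukai transform \cite{Mu} is $\Phi$, and
multiplication by $n$ is $[n]$.
\item $(D^{\leq0},D^{\geq0})$ is the standard t-structure on $D^b(A)$.
\item For a power series $P$ in the variable $\theta$, we set
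$\chi(E;P)=\int_A P(\theta)\ch(E)$.
\end{itemize}

\section{Stability conditions on abelian varieties}\label{sec:stab}

\subsection{Known results}

We use the notation $\sigma=(\cP,Z)$, $\phi^\pm_\sigma$ and $d(\sigma,\tau)$ of
\cite{Br}. All stability conditions on $D^b(A)$ are required to have the support
property for the lattice $\Lambda$ that is the image of $K(A)$ under
$E\mapsto(\chi(E;\theta^p))_{0\leq p\leq g}$. We write
$\phi_\sigma\leq\phi_\tau+a$ if $\phi^+_\sigma(E)\leq\phi^+_\tau(E)+a$ for all
$E$. By passing to orthogonals, this is equivalent to the same inequality for
$\phi^-$. We need four facts.

\begin{enumerate}[(S1)]
\item The map $\sigma\mapsto Z$ is a local homeomorphism. Suppose that a quadratic
form $\fq$ on $\Lambda_\R$ is nonnegative on $\sigma$-semistable classes, and
negative definite on $\ker Z_t$ along a path $Z_t$ starting at $Z$. Then the path
lifts, and $\fq$ stays nonnegative on semistable classes
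\cite{Br}, \cite[Proposition A.5]{BMS}.

\item Every $\sigma$ is invariant under translations and under $\Pic^0(A)$
\cite[Theorem 3.5.1]{Po}. Let $f\colon Y\to X$ be a finite map of projective
manifolds, and $\sigma$ a stability condition on $X$ with
$f_*\cO_Y\otimes\cP(\phi)\subseteq\cP(\geq\phi)$ for all $\phi$. Then there is a
stability condition $f^\sharp\sigma$ with central charge $Z\circ f_*$, for which
$E$ is semistable of phase $\phi$ if and only if $f_*E$ is
\cite[Corollary 2.2.2]{Po}. In particular $[n]^\sharp\sigma$ exists. Conjugating
by $\Phi$ gives $[n]_\sharp\sigma$, defined in the same way with $[n]^*$.

\item For every $\sigma$, the skyscraper sheaves are stable, all of the same phase
\cite[Theorem 1.1]{FLZ}. Conjugating by $\Phi$, we see that $\cO_A$ is stable.

\item There exists $\sigma$ with $\phi^+(E\otimes L^3)\leq\phi^+(E)+1$ for all $E$
\cite{Li1}.
\end{enumerate}

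To explain (S4): Li's stability condition is pulled back along the embedding
$A\subseteq\mathbb P^n$ given by $L^3$. On $\mathbb P^n$ it has the support property
for $K(\mathbb P^n)$, which gives the lattice $\Lambda$ on $A$. It also satisfies
his Bayer and Restriction-$N$ properties; these imply the stated inequality, and
they are inherited by the pullback.

We shall also use the following remark, which is the idea behind \cite{Ha}.

\begin{lemma}\label{lem:hom}
Let $G,K\in D^b(A)$. Suppose that, for all $\alpha$, we have
$H^i(G\otimes\alpha)=0$ for $i>0$ and $H^i(K\otimes\alpha)=0$ for $i\leq0$. Then
$\Hom(G,K)=0$.
\end{lemma}

\begin{proof}
By base change, $\Phi G\in D^{\leq0}$ and $\Phi K\in D^{\geq1}$.
\end{proof}

\subsection{Tame stability conditions}

For $t=a/n^2\in\Q$, put $M_t=[n]_*L^a$, so that $\ch(M_t)=n^{2g}e^{t\theta}$.
Applying $[n]^\sharp$, tensoring by a line bundle, and applying $[n]_\sharp$, we
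obtain a stability condition $\sigma^t$ with
\[
 \phi^\pm_{\sigma^t}(E)=\phi^\pm_\sigma(E\otimes M_t),\qquad
 Z_{\sigma^t}(v)=Z_\sigma(e^{t\theta}v).
\]
By (S2), it depends only on $t$, and $(\sigma^t)^{u}=\sigma^{t+u}$. Clearly
$d(\sigma^t,\tau^t)\leq d(\sigma,\tau)$.

\begin{lemma}\label{lem:bayer}
For $t>0$ we have $\phi_\sigma\leq\phi_{\sigma^t}$.
\end{lemma}

\begin{proof}
Replacing $\sigma$ by $[n]^\sharp\sigma$, we may assume that $t$ is an integer.
Let $E\in\cP(>\phi)$ and $F\in\cP(\leq\phi)$. By (S2),
Lemma~\ref{lem:hom} applies to $G=L^t$ and $K=E^\vee\otimes F$, and so
$\Hom(E\otimes L^t,F)=0$.
\end{proof}

\begin{lemma}\label{lem:same}
Suppose that $\sigma$ and $\tau$ have the same central charge, and that
$\phi_\sigma-b\leq\phi_\tau\leq\phi_\sigma+a$, where $(a,b)$ is $(1,1)$ or
$(\frac54,\frac14)$. Then $\sigma=\tau$.
\end{lemma}

\begin{proof}
Let $E\in\cP_\sigma(\phi)$, and let $F$ be its first Harder--Narasimhan factor for
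$\tau$, of phase $\psi$. Then $\phi^-_\sigma(F)\geq\psi-a$. Moreover $F$ is an
extension of $E$ by $(E/F)[-1]$, which lies in $\cP_\sigma(<\psi+b-1)$.

In the first case, $\psi>\phi$ would give $F\in\cP_\sigma[\psi-1,\psi)$, which is
incompatible with $Z(F)\in\R_{>0}e^{\ii\pi\psi}$. So $\phi_\tau\leq\phi_\sigma$,
and we conclude by symmetry. In the second case, $\psi>\phi+\frac34$ would give
$F\in\cP_\sigma[\psi-\frac54,\psi-\frac34]$, which is equally impossible. This
reduces us to the first case.
\end{proof}

\begin{definition}
We call $\sigma$ \emph{tame} if $\phi_{\sigma^t}\leq\phi_\sigma+1$ for some
rational $t>0$.
\end{definition}

Tame stability conditions exist by (S4). If $\sigma$ is tame, the inequality holds
for all smaller $t$ by Lemma~\ref{lem:bayer}. For small $t$, Lemma~\ref{lem:same}
then shows that $\sigma^t$ is the small deformation of $\sigma$ with central
charge $Z_{\sigma^t}$. Therefore $d(\sigma,\sigma^t)\to0$ as $t\to0^+$. It follows
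that tameness is an open and closed condition. It is also preserved by
$\sigma\mapsto\sigma^u$ and by $[n]_\sharp$.

If $E$ is semistable of phase $\phi$ for a tame $\sigma$, then
$E\otimes M_t\in\cP[\phi,\phi+1)$ for small $t>0$. Differentiating at $t=0$, we
get
\begin{equation}\label{eq:BG}
 \Im\bigl(Z(\theta v)\,\overline{Z(v)}\bigr)\geq0
 \quad\text{for every semistable class $v$.}
\end{equation}

\begin{prop}\label{prop:unique}
A tame stability condition is determined by its central charge and the phase of
the skyscraper sheaves.
\end{prop}

\begin{proof}
Since $[n]^\sharp\sigma$ determines $\sigma$, we may assume that the two stability
conditions $\sigma,\tau$ to be compared both satisfy
\begin{equation}\label{eq:restr}
 \phi^\pm(E)\leq\phi^\pm(E\otimes H)\leq\phi^\pm(E)+1,
\end{equation}
where $H=L^3$. We prove the following by induction on $\dim X$. Let $H$ be very
ample on a projective manifold $X$, and let $\sigma,\tau$ satisfy
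\eqref{eq:restr}, have the same central charge, and make all skyscraper sheaves
semistable of one common phase. Then $\sigma=\tau$.

This is clear if $\dim X=0$. For smooth $Y\in|H|$, both $\sigma$ and $\tau$
restrict to $Y$ by \eqref{eq:restr} and (S2), and the restrictions agree by
induction. Hence
\[
 \phi^+_\sigma(E\otimes\cO_Y)=\phi^+_\tau(E\otimes\cO_Y)\leq\phi^+_\tau(E)+1.
\]
By symmetry and Lemma~\ref{lem:same}, it is enough to find, for each $E\neq0$, a
smooth $Y$ with $\phi^+_\sigma(E)\leq\phi^+_\sigma(E\otimes\cO_Y)$.

Let $F$ be the first Harder--Narasimhan factor of $E$ for $\sigma$, and put
$\cG=\cH^{\dim X}(E^\vee\otimes F\otimes\omega_X)$. Choose $Y$ so that it meets
the support of $\cG$, if that is nonempty. Suppose that the desired inequality
fails. Then $\Hom(F\otimes H^k,E\otimes\cO_Y[i])=0$ for $k\geq0$ and $i\leq0$, so
the equation of $Y$ induces isomorphisms
\[
 \Hom(F\otimes H^{k+1},E)\cong\Hom(F\otimes H^k,E)\neq0.
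\]
For $k\gg0$, the right-hand side is dual to $H^0(X,\cG\otimes H^k)$. Thus
$\cG\neq0$ and $\cG|_Y=0$, a contradiction.
\end{proof}

\subsection{Multiplying the central charge by a linear form}\label{sec:moves}

Let $\Omega$ be the set of those $R\in\C[\theta]/(\theta^{g+1})$ with $R(0)=1$ for
which there is a tame stability condition $\sigma_R$ with central charge
$\ii\chi(-;R)$ and skyscraper sheaves of phase $\frac12$. It is nonempty and open.
By Proposition~\ref{prop:unique}, $\sigma_R$ is unique and depends continuously on
$R$. We abbreviate $\phi_{\sigma_R}$ to $\phi_R$.

\begin{lemma}\label{lem:speed}
Let $\sigma_t$ be a path of stability conditions with $Z_t$ of class $C^1$.
Suppose that $\Im(\dot Z_t(v)/Z_t(v))\leq\pi\mu$ for every $t$ and every
$\sigma_t$-semistable class $v$. Then $\phi^+_{\sigma_t}(E)-\mu t$ is
nonincreasing for every $E$.
\end{lemma}

\begin{proof}
Let $F$ be the first Harder--Narasimhan factor of $E$ at time $t$. For $u<t$ close
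to $t$, the phases of $(E/F)[-1]$ are below those of $F$, and therefore
\[
 \phi^+_{\sigma_u}(E)\geq\phi^+_{\sigma_u}(F)\geq\tfrac1\pi\arg Z_u(F)
 \geq\phi^+_{\sigma_t}(E)-\mu(t-u)-o(t-u).
\]
Since $\phi^+_{\sigma_t}(E)$ is continuous in $t$, this suffices.
\end{proof}

\begin{prop}\label{prop:omega}\leavevmode
\begin{enumerate}[\rm(a)]
\item $\Omega$ is stable under multiplication by $1+w\theta$ for $\Im w\leq0$, and
by $e^{u\theta}$ for $u\in\R$.
\item $\Omega$ contains $\prod_{k=1}^g(1+w_k\theta)$ whenever all $\Im w_k<0$.
\item For $R\in\Omega$ and real numbers $s<s'$, we have
$\phi_{(1+s\theta)R}\leq\phi_{(1+s'\theta)R}\leq\phi_{(1+s\theta)R}+1$.
\end{enumerate}
\end{prop}

\begin{proof}
(a) Let $Z$ be the central charge of $\sigma_R$, and put $Z'(v)=Z(\theta v)$,
$Z_w=Z+wZ'$ and $\fq=\Im(Z'\overline Z)$. Choose $C$ with $\|v\|\leq C|Z(v)|$ on
semistable classes. By \eqref{eq:BG}, the form
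$\fq_\varepsilon=\fq+\varepsilon(C^2|Z|^2-\|\cdot\|^2)$ is nonnegative on these
classes for all $\varepsilon>0$. On $\ker Z_w$ it equals
\[
 (\Im w+\varepsilon C^2|w|^2)\,|Z'|^2-\varepsilon\|\cdot\|^2 .
\]
If $\Im w<0$ and $\varepsilon$ is small, it is therefore negative definite on the
kernels along the whole segment from $0$ to $w$. By (S1),
$(1+w\theta)R\in\Omega$. Letting $\varepsilon\to0$, we also find that $\fq\geq0$
on the classes that are semistable for $\sigma_{(1+w\theta)R}$.

For real $s$, take $w$ close to $s$ with $\Im w<0$. Then
$R'=(1+s\theta)(1+w\theta)^{-1}R$ lies in the open set $\Omega$, and so does
$(1+s\theta)R=(1+w\theta)R'$. For rational $u$ we have
$\sigma_R^u=\sigma_{e^{u\theta}R}$, and the same trick handles real $u$.

(b) Call the product $R$, and take any $U\in\Omega$. Using $[n]_\sharp$, we see
that $U_n=U(\theta/n^2)$ lies in $\Omega$. For large $n$, the class of $RU_n^{-1}$
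is represented by a polynomial of degree $g$ close to $R$, which is again a product
of factors $1+w\theta$ with $\Im w<0$. Now apply (a).

(c) Let $\Im w<0$, and let $v$ be semistable for $\sigma_{(1+w\theta)R}$. Since
$\fq(v)\geq0$, either $Z'(v)=0$, or $Z_w(v)=Z'(v)(w-\omega)$ with
$\Im\omega\geq0$. So the derivative of $\arg Z_w(v)$ is $\leq0$ when $w$ moves
horizontally to the left. When $w$ moves counterclockwise, with unit angular speed,
on a circle with center $w_0$ in the lower half-plane, the derivative is $0$ or
$\Re\frac{w-w_0}{w-\omega}$. This is at most $\frac12$, because $\omega$ lies
outside the circle.

Apply Lemma~\ref{lem:speed} to the segment from $s'-\ii\delta$ to $s-\ii\delta$,
and to a counterclockwise arc from $s-\ii\delta$ to $s'-\ii\delta$ on such a
circle. Then let $\delta\to0^+$.
\end{proof}

\section{Hearts and rank functions}\label{sec:rank}

\subsection{Hearts}

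A \emph{linear form} will mean $\ell=a+s\theta$ with $a,s\in\R$, where $a>0$, or
$a=0$ and $s>0$. Its \emph{slope} is $s/a\in(-\infty,\infty]$. A \emph{product} is
a polynomial $P=\ell_1\cdots\ell_m$; we feel free to insert factors equal to $1$.
A product is \emph{generic} if its slopes are finite and distinct, and at least
$g$ of them are nonzero.

Let $P$ be generic. Normalize its factors as $\ell_k=1+s_k\theta$, and insert a
factor $1$ if there is none. Choose weights $\gamma_k\geq0$, at least $g$ of them
positive, and put
\[
 R=P\cdot\Bigl(1-\ii\sum_k\frac{\gamma_k\theta}{1+s_k\theta}\Bigr)
  =\prod_k(1+w_k\theta).
\]
The $w_k$ are the $s_k$ with $\gamma_k=0$, together with the solutions of
$\sum\gamma_k/(s_k-w)=-\ii$, which have $\Im w<0$. So $R\in\Omega$ by
Proposition~\ref{prop:omega}. We write
\[
 \cD_P^{\leq0}=\cP_{\sigma_R}(>0),\qquad \cA_P=\cP_{\sigma_R}(0,1],
\]
and $H^i_P$ for the cohomology functors of this t-structure. The imaginary part of
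the central charge is $\chi(-;P)$, so $\chi(-;P)\geq0$ on $\cA_P$.

The t-structure does not depend on the weights. Indeed, these form a convex set,
and $\cP(>0)$ is locally constant when $\Im Z$ is fixed. To see this, let
$d(\sigma,\tau)<\frac14$ and $E\in\cP_\sigma(>0)$. The part $F$ of $E$ in
$\cP_\tau(\leq0)$ lies in both $\cP_\tau(-\frac14,0]$ and
$\cP_\sigma(0,\frac14)$, and the sign of $\Im Z(F)$ forces $F=0$.

\begin{lemma}\label{lem:tilt}
Let $P$ and $P'$ be generic, with slopes $s_1<\dots<s_m$ and $s'_1<\dots<s'_m$.
\begin{enumerate}[\rm(a)]
\item If $s_k\leq s'_k$ for all $k$, then $\cD_P^{\leq0}\subseteq\cD_{P'}^{\leq0}$.
\item If in addition $s'_k\leq s_{k+1}$ for all $k<m$, then
$\cD_{P'}^{\leq0}\subseteq\cD_P^{\leq1}$.
\end{enumerate}
Both inclusions hold if $P'$ arises from $P$ by raising a single slope.
\end{lemma}

\begin{proof}
For the last sentence, give weight $0$ to the factor that changes, and apply
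Proposition~\ref{prop:omega}(c). For (a), raise the slopes one at a time, beginning
with the largest. In (b), $P'$ lies below a generic product with slopes
$s_2<\dots<s_m<s''$, and that product arises from $P$ by raising the single slope
$s_1$.
\end{proof}

Adding a factor is the special case where a slope moves away from $0$. Next we
locate the bundles $M_u$. Put $f_P(u)=\int_Ae^{u\theta}P=P(\partial_u)u^g$.

\begin{lemma}\label{lem:line}
For generic $P$, the polynomial $f_P$ has $g$ distinct real roots. If $u\in\Q$, and
$\nu$ of the roots are $\geq u$, then $M_u[\nu]\in\cA_P$.
\end{lemma}

\begin{proof}
By (S3), $\cO_A$ is stable for $\sigma_{e^{u\theta}R}$ for every $u\in\R$. Its
phase $\psi(u)$ is continuous, and for rational $u$ it is the $\sigma_R$-phase of
$M_u$. It lies in $[\frac12-g,\frac12]$, because $\Hom(\cO_A,\cO_x)$ and
$\Hom(\cO_x,\cO_A[g])$ are nonzero. The central charge is $\ii f_R(u)$, so $f_R$
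has no real roots.

It has no roots in the lower half-plane either. For if $f$ has none there, then
$\Im(f'/f)>0$ on that half-plane, and so $f+wf'$ has none when $\Im w\leq0$. Hence
$\psi$ increases strictly, by a total of $g$, and must run from $\frac12-g$ to
$\frac12$. It is an integer exactly at the zeros of $\Re f_R=f_P$.
\end{proof}

If all slopes of $P$ are positive, then so are the coefficients of $f_P$, and its
roots are negative. For $P=(1\pm\theta)^q$ we have $q^{-g}f_P(qu)\to(u\pm1)^g$, so
the roots of $f_P$ tend to $\mp\infty$ as $q\to\infty$.

\begin{lemma}\label{lem:compare}
Let $\cB$ be the heart of a bounded t-structure on $D^b(A)$ that contains all
skyscraper sheaves. Then every coherent sheaf has $\cB$-cohomology only in degrees
$0,\dots,g$. If $\cB$ also contains $L^{-n}\otimes\alpha$ for all $\alpha$, then it
contains every sheaf $\cG$ such that $H^i(\cG\otimes L^n\otimes\alpha)=0$ for all
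$i>0$ and all $\alpha$.
\end{lemma}

\begin{proof}
Testing against skyscraper sheaves gives $\cD^{\leq0}_\cB\subseteq D^{\leq0}$ and
$\cD^{\geq0}_\cB\subseteq D^{\geq-g}$. The first assertion follows by taking
orthogonals. For the second, let $K\in\cD^{\geq1}_\cB$. Then
$H^i(K\otimes L^n\otimes\alpha)=0$ for $i\leq0$, and so $\Hom(\cG,K)=0$ by
Lemma~\ref{lem:hom}.
\end{proof}

This applies to $\cB=\cA_P$, since skyscraper sheaves have phase $\frac12$.

\subsection{Rank functions}

For generic $P$, we define
\[
 h^i(E;P)=\chi\bigl(H^i_P(E);P\bigr)\geq0,\qquad h^*(E;P)=\sum_ih^i(E;P).
\]
These numbers are positively homogeneous in each factor of $P$. Call a sequence of
nonnegative numbers \emph{subexact} if each term is at most the sum of its two
neighbors.

\begin{prop}\label{prop:rank}
The functions $h^i(E;P)$ extend to all products, continuously in the factors, and
have the following properties.
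\begin{enumerate}[\rm(R1)]
\item For a distinguished triangle $E'\to E\to E''$, the sequence
\[
 \dots,\ h^i(E';P),\ h^i(E;P),\ h^i(E'';P),\ h^{i+1}(E';P),\ \dots
\]
is subexact.
\item If the slope of $\ell$ is at most that of $\ell'$, the sequence
\[
 \dots,\ h^i(E;\ell P),\ h^i(E;(\ell+\ell')P),\ h^i(E;\ell'P),\
 h^{i+1}(E;\ell P),\ \dots
\]
is subexact.
\end{enumerate}
\end{prop}

Property (R2) has two consequences that we use all the time. Extend
$h^*(E;\ell P)$ to all $\ell\in\R\oplus\R\theta$ as an even function. Then
\begin{equation}\label{eq:norm}
 \ell\mapsto h^*(E;\ell P)\ \text{is a seminorm, and}\quad
 |h^i(E;\ell P)-h^i(E;\ell'P)|\leq h^*(E;(\ell-\ell')P).
\end{equation}

\begin{proof}
For generic products, (R1) follows from the long exact cohomology sequence. For
(R2), put $\ell''=\ell+\ell'$. Lemma~\ref{lem:tilt} gives a chain
\[
 \dots\subseteq\cD^{\leq i}_{\ell P}\subseteq\cD^{\leq i}_{\ell''P}\subseteq
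 \cD^{\leq i}_{\ell'P}\subseteq\cD^{\leq i+1}_{\ell P}\subseteq\cdots.
\]
The corresponding truncations of $E$ form one finite filtration, which refines each
of the three cohomology filtrations. All terms of our sequence are therefore
additive over its graded pieces. Each piece lies in a single degree for each of
the three t-structures; in the order $\ell,\ell'',\ell'$, the degrees are
$(i,i,i)$, $(i+1,i,i)$ or $(i+1,i+1,i)$. So it contributes to three consecutive
terms of the sequence. By the linearity of $\chi$, the middle contribution is the
sum of the other two. This proves (R2), and hence \eqref{eq:norm}, whenever the
products involved are generic.

Now fix the number of factors. Expanding the $k$-th factor in a fixed basis of two
linear forms, we get $h^*(E;\prod\ell_k)\leq C\prod\|\ell_k\|$ for factors in
general position. By \eqref{eq:norm}, $h^i(E;-)$ is then Lipschitz on bounded
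sets. The bases can be chosen in general position with respect to any given generic
product, so the continuous extension agrees with the original function. For the
same reason it is unchanged by inserting a factor $1$. The inequalities pass to the
limit.
\end{proof}

By Lemma~\ref{lem:compare}, a sheaf has $h^i=0$ for $i<0$.

\section{Integrality and truncation}\label{sec:int}

Let $m\geq g$, and let
$\ell_1^-,\tilde\ell_1,\ell_2^-,\tilde\ell_2,\dots,\ell^-_m,\tilde\ell_m$ be linear
forms whose slopes are finite, nonzero and strictly increasing. Put
$\tilde P=\prod\tilde\ell_k$. A \emph{corner} is a product that contains, for each
$k$, one of the two forms $\ell_k^-,\tilde\ell_k$.

\begin{lemma}\label{lem:box}
Let $E'\to E\to E''$ be the triangle with $E'\in\cD^{\leq i}_{\tilde P}$ and
$E''\in\cD^{\geq i+1}_{\tilde P}$. Then $h^*(E';C)+h^*(E'';C)=h^*(E;C)$ for every
corner $C$.
\end{lemma}

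\begin{proof}
By Lemma~\ref{lem:tilt}, $E'\in\cD_C^{\leq i+1}$ and $E''\in\cD_C^{\geq i+1}$. So
all connecting maps in the long exact sequence for $H^\bullet_C$ vanish.
\end{proof}

The Chern character of a vector bundle on a torus is an integral class. Hence
\[
 \Gamma_p=\{\chi(E;\theta^p)\mid E\in D^b(A)\}
\]
is a subgroup of $\Z$, and it is zero for $p>g$. The class $\theta^l/l!$ is
primitive, so if $(A,\Theta)$ is Hodge general in codimension $\leq l$, then
\begin{equation}\label{eq:hodge}
 \Gamma_{g-l}=\frac{g!}{l!}\,\Z .
\end{equation}

\begin{prop}\label{prop:int}
We have $h^i(E;\theta^p)\in\Gamma_p$ for all $E$, $i$ and $p$.
\end{prop}

\begin{proof}
Write $\theta^p=\ell_1\cdots\ell_m$ with $m\geq g$, the factors $1$ coming before
the factors $\theta$. For small $\eta>0$, put
\[
 (\ell_k^-,\tilde\ell_k)=
 \begin{cases}
 (1-\eta^{2k-1}\theta,\ 1-\eta^{2k}\theta)&\text{if }\ell_k=1,\\
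 (\eta^{2k-1}+\theta,\ \eta^{2k}+\theta)&\text{if }\ell_k=\theta.
 \end{cases}
\]
Then $\ell_k=(1+O(\eta))\tilde\ell_k+O(\eta)\ell_k^-$. Let $E'$ be as in
Lemma~\ref{lem:box}. It depends on $\eta$, but $|\chi(E';C)|\leq h^*(E;C)=O(1)$ at
every corner. Consequently
\[
 \chi(E';\theta^p)=\chi(E';\tilde P)+O(\eta)
 =\sum_{r\leq i}(-1)^rh^r(E;\theta^p)+O(\eta).
\]
The left-hand side lies in the discrete group $\Gamma_p$, and so the sum on the
right does too.
\end{proof}

The next proposition describes the numerical invariants of a truncation of a sheaf
$\cF$, taken at a product that has $j$ prescribed slopes and $g-j$ slopes tending
to infinity.

\begin{prop}\label{prop:trunc}
Let $\cF$ be a coherent sheaf, let $1\leq j\leq g$, and let
$0<s_1<\dots<s_j$. There are numbers $e^i(P)\in[0,\infty]$, defined for all
products $P$, that are homogeneous in each factor, satisfy \textup{(R2)}, and have
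the following properties.
\begin{enumerate}[\rm(a)]
\item $e^i(\theta^p)\in\Gamma_p\cup\{\infty\}$, and $e^i(\theta^p)=0$ for $p>g$.
\item Let $P=\theta^{g-j}\prod_{k=1}^j(1+s'_k\theta)$, where
$s_k\leq s'_k<s_{k+1}$ and $s_{j+1}=\infty$. Then $\sum_ie^i(P)\leq h^0(\cF;P)$.
\item Let $P=\theta^{g-l}Q$ with $j\leq l\leq g$, where all slopes of $Q$ are
$\leq s_1$ and at most $l$ of them are positive. Then
\[
 e^i(P)=0\ \text{ for }i<0,\qquad e^0(P)=h^0(\cF;P),\qquad e^1(P)\leq h^1(\cF;P).
\]
\end{enumerate}
\end{prop}

\begin{proof}
For $k\leq j$, put $\tilde\ell_k=1+s_k\theta$, and fix $\ell_k^-$ of slightly
smaller slope. For $j<k\leq g$, put
\[
 t_k=\eta^{4^k},\qquad \tilde\ell_k=t_k+\theta,\qquad \ell_k^-=\sqrt{t_k}+\theta .
\]
Let $E'\to\cF\to E''$ be the triangle with $E'\in\cD^{\leq0}_{\tilde P}$ and
$E''\in\cD^{\geq1}_{\tilde P}$, and define
\[
 e^i(P)=\limsup_{\eta\to0}h^i(E';P).
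\]
Homogeneity and (R2) are inherited, and (a) follows from
Proposition~\ref{prop:int}.

Let $G$ stand for $E'$ or $E''$. For $k>j$, the coordinates of $\theta$ in the
basis $\ell_k^-,\tilde\ell_k$ are $O(1)$, and those of $1$ are $O(t_k^{-1/2})$. By
Lemma~\ref{lem:box} and \eqref{eq:norm},
\begin{equation}\label{eq:size}
 h^*(G;\theta^{g-l})=O\Bigl(\prod_{j<k\leq l}t_k^{-1/2}\Bigr)
 \qquad(0\leq l\leq g).
\end{equation}
Now fix $l\geq j$ and any product $Q$, and compare $P=\theta^{g-l}Q$ with
$P_\eta=Q\prod_{k>l}\tilde\ell_k$. By \eqref{eq:norm},
\[
 |h^i(G;P)-h^i(G;P_\eta)|\leq\sum_{\emptyset\neq I\subseteq\{l+1,\dots,g\}}
 \Bigl(\prod_{k\in I}t_k\Bigr)\,h^*\bigl(G;\theta^{g-l-|I|}Q\bigr).
\]
Expand $Q$ into monomials, and use \eqref{eq:size} together with
$h^*(G;\theta^p)=0$ for $p>g$. Each term is
$O(t_{l+1}^{1/2}\prod_{j<k\leq l}t_k^{-1/2})$, which tends to $0$. It therefore
suffices to check (b) and (c) with $P_\eta$ in place of $P$.

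In (b), Lemma~\ref{lem:tilt} gives $E'\in\cD^{\leq0}_{P_\eta}$ and
$E''\in\cD^{\geq0}_{P_\eta}$. As $\cF\in\cD^{\geq0}_{P_\eta}$, it follows that $E'$
is a subobject of $H^0_{P_\eta}(\cF)$ in $\cA_{P_\eta}$.

In (c), $P_\eta$ is a limit of generic products obtained from $\tilde P$ by lowering
slopes and adding factors of negative slope. Hence $h^i(E'';P_\eta)=0$ for
$i\leq0$, and (R1) gives the three assertions.
\end{proof}

\section{The ideal sheaf of a subvariety}\label{sec:ideal}

From now on, $S\subseteq A$ is an irreducible subvariety of codimension $c\geq2$,
and
\[
 \cF=\cI_S\otimes L .
\]

\begin{lemma}\label{lem:less}
For $0\leq l\leq g$ we have $h^0(\cF;\theta^{g-l})\leq g!/l!$, with strict
inequality if $l\geq c$.
\end{lemma}

\begin{proof}
By (R1), $h^0(\cF;P)\leq h^0(L;P)$ for all $P$. If the slopes of $P$ are
nonnegative, then $h^0(L;P)=\chi(L;P)$ by Lemma~\ref{lem:line}. This proves the
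first assertion.

Let $l\geq c$ and $P=\theta^{g-l}(1+\theta)^q$. Consider a generic product
consisting of factors of positive slope and one arbitrary factor. By
Lemmas~\ref{lem:tilt} and~\ref{lem:line}, $L$ lies in a single degree for it,
namely $0$ or $1$. In the limit we get
\[
 h^0(L;(1+s\theta)P)=\max\bigl(0,\ \chi(L;P)+s\,\chi(L;\theta P)\bigr)
 \qquad(s\in\R).
\]
Both $\chi(L;P)$ and $\chi(L;\theta P)$ are positive. The function
$s\mapsto h^0(\cF;(1+s\theta)P)$ is convex by (R2), and it vanishes at the negative
zero of $\chi(L;(1+s\theta)P)$. The ratio of these two functions is therefore
nondecreasing for $s\geq0$. Comparing $s=0$ and $s=1$, we see that
$h^0(\cF;P)/\chi(L;P)$ is nondecreasing in $q$.

For $q\gg0$, Serre vanishing and Lemmas~\ref{lem:line} and~\ref{lem:compare} put
$\cF$ in the heart of every generic product near $(1+\theta)^q$. It stays in the
heart when we add factors of positive slope. Thus
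\[
 h^0(\cF;P)=\chi(\cF;P)=\chi(L;P)-\chi(L|_S;P).
\]
The last term is a polynomial in $q$ of degree $l-c$ with positive leading
coefficient. So the ratio is less than $1$ for $q\gg0$, and hence for $q=0$.
\end{proof}

\begin{lemma}\label{lem:depth}
For $c<l\leq g$, $i\leq1$ and $q\gg0$, we have
$h^i(\cF;\theta^{g-l}(1-\theta)^q)=0$.
\end{lemma}

\begin{proof}
Put $P=\theta^{g-l}(1-\theta)^q$, and fix $a\in\Z$. For $q\gg0$, the line bundle
$L^a$ lies in degree $g$ for generic products near $(1-\theta)^q$, by
Lemma~\ref{lem:line}. Each further factor lowers the degree by at most one, so
$h^i(L^a;P)=0$ for $i<l$.

Choose a complete intersection $Y\supseteq S$ of $c$ divisors in $|L^n|$. Since $S$
is a component of $Y$, there is an injection $L|_S\hookrightarrow L^a|_Y$ for some
$a$. The Koszul resolution and (R1) give $h^i(L^a|_Y;P)=0$ for $i<l-c$ and
$q\gg0$. Hence $h^0(L|_S;P)=0$. Now apply (R1) to $\cF\to L\to L|_S$.
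\end{proof}

Small positive slopes see the theta dual. Consider the anti-equivalence
$\Psi(E)=(\Phi E)^\vee$, and the sheaf $\cG=\cH^0(\Psi\cF)$. It is the quotient of
the line bundle $\Psi L$ that is cut out by the vanishing of
$\Phi L\to\Phi(L|_S)$. So $\cG$ is a line bundle on the scheme $V(S)$, up to the
sign in the identification of $\Pic^0(A)$ with $A$; compare \cite[\S4]{PP}.

\begin{lemma}\label{lem:germ}
For $0\leq q\leq g$ and all sufficiently small $\delta>0$,
\[
 h^0(\cF;(1+\delta\theta)^q)=\sum_{r=0}^q\binom qr\delta^r\,
 \frac{r!}{(g-r)!}\int_A\theta^{g-r}\ch_r(\cG).
\]
\end{lemma}

\begin{proof}
Choose $n$ so large that every cohomology sheaf of $\Psi\cF$ satisfies the
vanishing in Lemma~\ref{lem:compare}. Let $P$ be generic, with $g$ small positive
slopes. The roots of $f_P$ lie in $(-1/n,0)$, so $\cA_P$ contains all $\alpha$ and
all translates of $M_{-1/n}[g]$, where $M_{-1/n}=[n]_*L^{-n}$. By
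\cite[(3.4) and Proposition 3.11]{Mu}, $\Psi$ takes these to the skyscraper sheaves
and to direct sums of copies of the line bundles $L^{-n}\otimes\alpha$.

By Lemma~\ref{lem:compare}, the heart $\Psi(\cA_P)$ contains all cohomology sheaves
of $\Psi\cF$. Therefore $H^0_P(\cF)=\Psi^{-1}\cG$, and
$h^0(\cF;P)=\chi(\Psi^{-1}\cG;P)$. This extends to $P=(1+\delta\theta)^q$ by
continuity. Finally, the action of $\Phi$ on cohomology gives
\[
 \frac1{r!}\,\chi(\Psi^{-1}\cG;\theta^r)
 =\frac1{(g-r)!}\int_A\theta^{g-r}\ch_r(\cG).\qedhere
\]
\end{proof}

\section{The proofs of the main results}\label{sec:proof}

Assume now that $(A,\Theta)$ is Hodge general in codimension $\leq c+1$. If $c=g$,
then $S$ is a point and $V(S)$ is a translate of $\Theta$. So we may suppose that
$g\geq c+1$. Put
\[
 j=c+1,\qquad M=j!\,(4j+1)^j(2j+1)^j .
\]
For $B\geq1$, we say that \emph{condition $(k,B)$} holds if
\[
 h^0\Bigl(\cF;\theta^{g-j}\prod_{r=1}^j(1+u_r\theta)\Bigr)\leq g!\,B\,u^{j-k}
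 \qquad\text{whenever } 0\leq u_1,\dots,u_j\leq u\leq1/B.
\]
By Lemma~\ref{lem:less}, Proposition~\ref{prop:int} and \eqref{eq:hodge}, we have
$h^0(\cF;\theta^{g-l})=0$ for $c\leq l\leq j$, and $h^0(\cF;\theta^{g-l})\leq g!$
for $l<c$. Expanding the product by (R2), we find that condition $(c-1,2^j)$ holds.

\begin{prop}\label{prop:main}
Suppose that condition $(k,B)$ holds, where $0\leq k\leq c-1$, and put
$B'=2^j(2MB)^c$. Then $\dim V(S)\leq k$, and the $k$-dimensional part of $V(S)$ has
class $m\,\theta^{g-k}/(g-k)!$ with $0\leq m\leq B'$. If $m=0$, then condition
$(k-1,B')$ holds.
\end{prop}

\begin{proof}
Let $\varepsilon=1/(2MB)$, apply Proposition~\ref{prop:trunc} with
$s_r=2r\varepsilon$, and put
\[
 b^i_l=\frac{l!}{g!}\,e^i(\theta^{g-l}).
\]
Let $\ell=1+\delta\theta$, where $0<\delta\leq s_1$ is small enough for
Lemma~\ref{lem:germ}. We begin with a remark. Suppose that
$e^i(\theta^p)=e^{i+1}(\theta^p)=0$ for $p_0\leq p<p_1$. Then
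\begin{equation}\label{eq:lift}
 e^i(\theta^{p_0}\ell^q)=0\ \text{ for }q<p_1-p_0,\qquad
 e^i(\theta^{p_0}\ell^{p_1-p_0})=\delta^{p_1-p_0}\,e^i(\theta^{p_1}).
\end{equation}
Indeed, the sequence $e^i(P),\ e^i(\ell P),\ \delta e^i(\theta P),\ e^{i+1}(P)$ is
subexact. By induction on $q$, both $e^i$ and $e^{i+1}$ vanish at $\theta^p\ell^q$
when $p\geq p_0$ and $p+q<p_1$. For $P=\theta^p\ell^q$ with $p+q=p_1-1$, it follows
that $e^i(\ell P)=\delta e^i(\theta P)$.

\smallskip
\textbf{Step 1}: \emph{For $k<l\leq j$ all $b^i_l$ vanish, and for $l\leq k$ they
are integers $\leq(2MB)^c$.}

For $1\leq r\leq j$, use the basis $1+2r\varepsilon\theta$,
$1+(2r+1)\varepsilon\theta$. In it, the absolute values of the coordinates of $1$
add up to at most $4j+1$, and those of $\theta$ to $2/\varepsilon$.
Proposition~\ref{prop:trunc}(b) and condition $(k,B)$ bound $\sum_ie^i$ at the $2^j$
resulting products. Since $\sum_ie^i$ is a seminorm in each factor, we get, for
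$0\leq l\leq j$,
\[
 \sum_ib^i_l\leq l!\,(4j+1)^l\,(2/\varepsilon)^{j-l}\,
 B\,\bigl((2j+1)\varepsilon\bigr)^{j-k}\leq MB\,\varepsilon^{l-k}.
\]
This is at most $\frac12$ for $l>k$, and at most $(2MB)^c$ for $l\leq k$. The
$b^i_l$ are integers by Proposition~\ref{prop:trunc}(a) and \eqref{eq:hodge}.

\smallskip
\textbf{Step 2}: \emph{$b^i_l=0$ for $0\leq l\leq j$ and $i\leq l-j+1$.}

We use descending induction on $l$; the case $l>k$ is covered by Step 1. If
$l\leq k$, then $i\leq k-j+1<0$. By induction, \eqref{eq:lift} applies with
$p_0=g-j$ and $p_1=g-l$. It gives
$\delta^{j-l}e^i(\theta^{g-l})=e^i(\theta^{g-j}\ell^{j-l})$, which is zero by
Proposition~\ref{prop:trunc}(c).

\smallskip
\textbf{Step 3}: \emph{$e^i(\theta^{g-l}\lambda^q)=0$ for $j\leq l\leq g$, $i\leq1$
and $q\geq0$, where $\lambda=1-\theta$.}

Since $\lambda+\theta=1$, property (R2) gives
\begin{equation}\label{eq:two}
 e^i(\lambda P)\leq e^i(P)+e^{i-1}(\theta P),\qquad
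 e^i(P)\leq e^i(\lambda P)+e^i(\theta P).
\end{equation}
For $l=j$, the first inequality yields
\[
 e^i(\theta^{g-j}\lambda^q)\leq\sum_r\binom qr\,e^{i-r}(\theta^{g-j+r}).
\]
The terms with $r\leq j$ vanish by Step 2, and the others by
Proposition~\ref{prop:trunc}(a). For $l>j$ we use induction on $l$. The claim holds
for $q\gg0$, by Proposition~\ref{prop:trunc}(c) and Lemma~\ref{lem:depth}. The
second inequality in \eqref{eq:two} and the induction hypothesis let us descend from
$q+1$ to $q$.

\smallskip
\textbf{Step 4}: \emph{The class of $V(S)$.}

Put $m=b^0_k$. By Steps 1 and 3, we have $e^0(\theta^p)=e^1(\theta^p)=0$ for all
$p<g-k$. Apply \eqref{eq:lift} with $p_0=0$ and $p_1=g-k$, and then
Proposition~\ref{prop:trunc}(c) with $l=g$. The result is
\[
 h^0(\cF;\ell^q)=0\ \text{ for }q<g-k,\qquad
 h^0(\cF;\ell^{g-k})=\delta^{g-k}\,\frac{g!}{k!}\,m .
\]
By Lemma~\ref{lem:germ}, $\int\theta^{g-r}\ch_r(\cG)$ is zero for $r<g-k$, and
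equals $m\,g!/(g-k)!$ for $r=g-k$. So $\dim V(S)\leq k$, and the $k$-dimensional
part of $V(S)$ has degree $m\,g!/(g-k)!$. By the hard Lefschetz theorem, all Hodge
classes in $H^{2g-2k}(A,\Q)$ are multiples of $\theta^{g-k}$, so the class is as
claimed.

Finally, suppose that $m=0$, so that $b^0_l=0$ for $k\leq l\leq j$. Let
$Q=\prod_{r=1}^j(1+u_r\theta)$ with $0\leq u_r\leq u\leq1/B'$; note that
$1/B'\leq s_1$. By Proposition~\ref{prop:trunc}(c) and (R2),
\[
 h^0(\cF;\theta^{g-j}Q)=e^0(\theta^{g-j}Q)
 \leq\sum_{l<k}\binom jl\,u^{j-l}\,\frac{g!}{l!}\,b^0_l
 \leq g!\,B'\,u^{j-k+1}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Define $B_0=2^{c+1}$ and $B_{n+1}=2^{c+1}(2MB_n)^c$, and put $N(c)=B_c$. Starting
from condition $(c-1,B_0)$, apply Proposition~\ref{prop:main} for
$k=c-1,c-2,\dots$, until $k=\dim V(S)$. This takes at most $c$ steps.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
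A local equation of $\Theta$ vanishes on $S$ together with its first derivatives.
Hence $V(S)$ contains the first infinitesimal neighborhood of the origin, which has
length $g+1>N(c)$. By Theorem~\ref{thm:B}, $V(S)$ cannot be finite. Let $V$ be an
irreducible component of maximal dimension $k$. Its class is an integral Hodge
class, hence a positive integer multiple of $\theta^{g-k}/(g-k)!$, and the multiple
is at most $N(c)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:C}]
Let $V$ be as in Theorem~\ref{thm:A}, and note that $g\geq N(c)\geq4k$. The
difference map pushes $[V\times V]$ forward to
$m^2\binom{2k}k\,\theta^{g-2k}/(g-2k)!$. So $Y=V-V$ has dimension $2k$ and degree at
most $4^km^2g^{2k}$.

The projectivized tangent cone of $Y$ at the origin contains $\mathbb P(T_xV)$ for
every smooth point $x\in V$. The union of these spaces is irreducible. It spans
$\mathbb P(T_0A)$, because $A$ has Picard number one and is therefore generated by
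$Y$. Thus the projectivized tangent cone has a nondegenerate component of dimension
$2k-1$ in $\mathbb P^{g-1}$, and the multiplicity of $Y$ at the origin is at least
$g-2k+1\geq g/2$. The Seshadri constant $\epsilon$ of $\Theta$ therefore satisfies
\[
 \epsilon^{2k}\leq2\cdot4^k\,m^2\,g^{2k-1},
\]
where $k\leq c-1$ and $m\leq N(c)$. The minimal squared length of a nonzero period
is at most $4\epsilon/\pi$ by \cite{La}.
\end{proof}

\section{Questions and open problems}\label{sec:questions}

In the examples from the introduction, $V(S)$ is a sum of two curves. Our argument
does not produce a curve when $k\geq2$, and in particular it does not characterize
Jacobians or Prym varieties.

\begin{question}
In the situation of Theorem~\ref{thm:A}, does $A$ contain a curve of class
$m\,\theta^{g-1}/(g-1)!$, with $m$ bounded in terms of $c$?
\end{question}

Apart from identifying the class of $V$, the proof of Theorem~\ref{thm:B} uses the
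assumption on Hodge classes only through \eqref{eq:hodge}. Some assumption is
necessary: on a product $A_1\times A_2$, the theta dual of $S_1\times A_2$ contains
$A_2$ for every $S_1\subseteq\Theta_1$.

\begin{question}
Do Theorems~\ref{thm:A} and~\ref{thm:B} hold for all simple abelian varieties, if
the class of $V$ is replaced by its degree?
\end{question}

Finally, our constant $N(c)$ grows at least doubly exponentially, while the
classical examples have $m\leq4$.

\begin{question}
What is the true order of growth of $N(c)$?
\end{question}

\end{document}
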